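\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{observation}[thm]{Observation}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\range}[1]{\langle #1\rangle}

\begin{document}

\title{Universality of kinetically constrained lattice gases in every dimension $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

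\begin{abstract}
We classify kinetically constrained lattice gases on $\Z^d$, for all $d\ge2$ and all monotone constraints of finite range. There are $d+2$ universality classes, and the class of a model can be read from the set of filled half-spaces that it leaves frozen. In $d$ of the classes the model is ergodic and diffusive at every density. As the density approaches $1$, the inverse of the diffusion coefficient grows at most polynomially in the first of them, and as an exponential iterated $1,\dots,d-1$ times in the others. One further class has an ergodicity phase transition, and the last is never ergodic. In contrast with dimension one, conservation of particles never creates a phase transition by itself. For example, the conservative East model is ergodic at all densities when $d\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

A kinetically constrained lattice gas (KCLG) is an exclusion process in which a particle may jump only if it sees a suitable pattern of vacancies around it. Such models were proposed by Kob and Andersen \cite{KA} to describe the caging of molecules in a glass. Their equilibrium is a product measure, but their dynamics can be extremely slow, or frozen altogether. Since the choice of the constraint is largely arbitrary, one would like to know which of its features matter. When is a KCLG ergodic, when is it diffusive, and how slow is it at high density?

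Without a conservation law, a model is governed by a bootstrap percolation process, and these processes have been classified. This was done in the plane in \cite{BSU,BBPS}, and in all dimensions by Balister, Bollob\'as, Morris and Smith \cite{BBMSupper,BBMSlower,BBMSsub}. We refer to \cite{HT} for the consequences for kinetically constrained spin models.

For KCLGs the picture has been far less complete. \emph{Noncooperative} models, in which a finite group of vacancies can travel unaided, are ergodic and diffusive \cite{BT,Snoncoop}. Among cooperative models in dimension $d\ge2$, this is known for the Kob--Andersen model \cite{TBF,CMRT,MST,SKA}, by arguments built on its particular combinatorics. The problem of deciding which constraints give a positive diffusion coefficient is pointed out in \cite{SThomson}. Recently Shapira \cite{S1d} classified the one-dimensional models into three classes. His result shows that bootstrap percolation can give the wrong answer: the conservative East model on $\Z$ freezes at high density (see also \cite{WY}), although its non-conservative version never does.

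Here we give the classification in every dimension $d\ge2$. We prove that a KCLG is ergodic at all densities if and only if its bootstrap percolation is not subcritical, and that the same condition characterizes diffusivity at all densities. We also find the scale at which the diffusion coefficient vanishes. On this finer level conservation does matter: East-like models, whose bootstrap percolation has polynomial length scales, join the class of the two-dimensional Kob--Andersen model.

The difficulty is that a growing empty region has to put the particles it removes somewhere. We keep only a sparse grid of corridors empty, and pack the particles in the cells of this grid. For $d\ge2$ the grid is connected however small its density, so a growing region collects more vacancies than it uses. The grid plays, for a general constraint, the role of the frames of Toninelli, Biroli and Fisher \cite{TBF}. We also need statements on bootstrap percolation that are finer than the bounds on the critical length in \cite{BBMSupper,BBMSlower}. We prove them from scratch, using the notions of resistance and induced process introduced in those papers.

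Section \ref{sec:setting} contains the definitions and the two theorems. Section \ref{sec:growth} constructs a growth mechanism that ignores conservation, and Section \ref{sec:cons} implements it with particle jumps. Ergodicity is treated in Section \ref{sec:erg} and diffusivity in Section \ref{sec:D}. Section \ref{sec:remark} gives examples and compares with dimension one.

\section{Setting and main results}\label{sec:setting}

Throughout, $d\ge2$ and $B_n=\{-n,\dots,n\}^d$. A site $x$ is empty in $\eta$ if $\eta(x)=0$, and $\eta^{xy}$ is obtained from $\eta$ by exchanging the values at $x$ and $y$. Unit vectors are the vectors $\pm e_1,\dots,\pm e_d$.

\begin{defn}
A KCLG is the Markov process on $\{0,1\}^{\Z^d}$ with generator
\[
\mathcal Lf(\eta)=\frac12\sum_{x,y}c(x,y,\eta)\big(f(\eta^{xy})-f(\eta)\big),
\]
where the rates $c(x,y,\eta)=c(y,x,\eta)\in[0,\infty)$ have the following properties.
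\begin{enumerate}
\item They are translation invariant, and vanish unless $x,y$ are nearest neighbors.
\item For some $R\ge1$, $c(x,y,\eta)$ depends only on the sites of $(x+B_R)\setminus\{x,y\}$.
\item They are non-increasing in $\eta$.
\item For neighbors $x,y$, the rate is positive in the empty configuration.
\end{enumerate}
\end{defn}

Properties (1)--(3) are those of \cite{S1d}. Property (4) only excludes models in which no particle ever jumps along some axis. The product measure $\mu=\mu_q$, under which each site is empty with probability $q\in(0,1)$, is reversible.

\begin{defn}
An exchange is \emph{legal} if its rate is positive. Two configurations are \emph{connected} if they are joined by a finite path of legal exchanges. As in \cite{S1d}, the model is \emph{ergodic} at $q$ if $\mu_q$-almost every $\eta$ is connected to $\eta^{0,e}$ for every unit vector $e$.
\end{defn}

\begin{defn}\label{def:D}
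For $v\in\R^d$ and a local function $f$, with translates $\tau_xf$, consider the formal sum $\Phi(\eta)=\sum_x\big((v\cdot x)\eta(x)+\tau_xf(\eta)\big)$. Its increments under finite changes of $\eta$ are well defined. The \emph{diffusion coefficient} is the symmetric matrix $D=D(q)$ given by the Green--Kubo formula in its variational form \cite[Proposition II.2.2]{Spohn}:
\[
v\cdot Dv=\frac{\inf_f\cE(\Phi)}{2q(1-q)},\qquad
\cE(\Phi)=\sum_{i=1}^d\mu\Big[c(0,e_i,\eta)\big(\Phi(\eta^{0,e_i})-\Phi(\eta)\big)^2\Big].
\]
An inequality between $D$ and a number refers to all the eigenvalues of $D$.
\end{defn}

\begin{defn}
A set $X\subset B_R\setminus\{0\}$ is a \emph{rule} of the model if it contains a unit vector $e$, called an \emph{exit} of $X$, such that $c(0,e,\bone_{X^c})>0$. A direction $u\in\R^d\setminus\{0\}$ is \emph{unstable} if some rule lies in $\{x:x\cdot u<0\}$, and \emph{stable} otherwise.
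\end{defn}

Thus a particle at $x$ can jump if and only if $x+X$ is empty for some rule $X$. The direction $u$ is stable when no particle can jump in the configuration $\bone_{\{x\cdot u\ge0\}}$.

\begin{defn}[Resistance \cite{BBMSupper}]
A \emph{family} $\cU$ in a linear subspace $W\subset\R^d$ is a finite collection of finite subsets of $(W\cap\Z^d)\setminus\{0\}$, again called rules. For $u\in W\setminus\{0\}$, the \emph{induced family} in $W\cap u^\perp$ is
\[
\cU_u=\{X\cap u^\perp:X\in\cU,\ x\cdot u\le0\text{ for all }x\in X\}.
\]
The \emph{resistance} is $r(\cU)=0$ if $\emptyset\in\cU$. Otherwise it is defined by induction on $\dim W$ as
\[
r(\cU)=1+\min_{w\in W\setminus\{0\}}\ \max_{u\in W,\ u\cdot w>0}r(\cU_u),
\]
with $r(\cU)=\infty$ when $W=\{0\}$. The resistance $r$ of a KCLG is that of its family of rules in $\R^d$.
\end{defn}

The stable directions of $\cU_u$ are those $u'$ for which $u+\eps u'$ is stable for small $\eps>0$. Hence this is the definition of \cite[Section 2]{BBMSupper}, except that we write $\infty$ for the value $\dim W+1$. The number $r\in\{1,\dots,d,\infty\}$ depends only on the set of stable directions. By \cite[Lemma 2.7]{BBMSupper}, $r=\infty$ exactly when the family is \emph{subcritical}, meaning that every open half-space $\{u:u\cdot w>0\}$ contains a non-empty open set of stable directions.

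\begin{thm}\label{thm:erg}
Every KCLG in dimension $d\ge2$ falls in one of three cases.
\begin{enumerate}
\item If $r<\infty$, it is ergodic at every $q\in(0,1)$.
\item If all directions are stable, it is ergodic at no $q\in(0,1)$.
\item If $r=\infty$ and some direction is unstable, it is ergodic for $q$ close to $1$, and not ergodic for $q$ close to $0$.
\end{enumerate}
\end{thm}

The diffusion coefficient divides the first case into $d$ classes, which makes $d+2$ in all. Write $\exp_k$ for the exponential iterated $k$ times, with $\exp_0(t)=t$. Here and below $C$ and $\alpha$ denote large and small positive constants. They may change from line to line, and do not depend on $q$ or on the length scales.

\begin{thm}\label{thm:D}
Consider a KCLG in dimension $d\ge2$.
\begin{enumerate}
\item If $r<\infty$, then $D(q)>0$ for every $q\in(0,1)$. Moreover, for small $q$:
\begin{enumerate}
\item if the stable directions do not span $\R^d$, then $D(q)\ge q^C$;
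\item if they span $\R^d$, then with $s=\max(r,2)$,
\[
\frac1{\exp_{s-1}(q^{-C})}\le D(q)\le\frac1{\exp_{s-1}(q^{-\alpha})}.
\]
\end{enumerate}
\item If $r=\infty$, then $D(q)=0$ for $q$ close to $0$, and $D(q)>0$ for $q$ close to $1$.
\end{enumerate}
\end{thm}

The condition in (1a) forces $r=1$. For spin models it defines the supercritical unrooted class \cite{Mareche}.

\section{Growth without conservation}\label{sec:growth}

We follow the general plan of \cite{BBMSupper}: a polytope grows forward, and occasionally sideways, through the induced processes on its faces. Taking the polytope to be a zonotope removes the geometric difficulties. It also lets us record the additional information needed in Section \ref{sec:cons}.

In this section and the next $q\le1/2$. The symbol $\lambda_s$ stands for a quantity of the form $\exp_{s-1}(q^{-C})$ if $s\ge1$, and for a large constant if $s=0$. Like $C$, it may change from one occurrence to another.

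\subsection{Induced families}

Let $\cU$ be a family in $W$ and $s<\infty$. A vector $w\in W\setminus\{0\}$ is an \emph{$s$-direction} if $r(\cU_u)\le s-1$ whenever $u\cdot w>0$. The family is \emph{$s$-regular} if $r(\cU)\le s$ and $r(\cU_u)\le s$ for all $u\ne0$.

\begin{lem}\label{lem:families}\leavevmode
\begin{enumerate}
\item If the rules lie in a subspace $W'\subset W$, the resistance in $W'$ is at most the resistance in $W$.
\item If $W$ is spanned by lattice vectors and $1\le r(\cU)\le s$, there is an $s$-direction in $\Z^d$.
\item Let $w$ be an $s$-direction. If $u\cdot w>0$, then $\cU_u$ is $(s-1)$-regular. If $u\cdot w=0$, then $w$ is an $s$-direction of $\cU_u$.
\item If $\cU$ is $s$-regular, so is every $\cU_u$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use induction on $\dim W$, and may assume that the resistance in $W$ is positive and finite. Let $w$ attain the minimum defining it. If $w\in W'$, use the same $w$ in $W'$ and apply the induction hypothesis to the induced families. Otherwise let $u$ be the component of $w$ orthogonal to $W'$. Then $u\cdot w>0$ and $\cU_u=\cU$, so the resistance of $\cU$ in $W\cap u^\perp$ is smaller than in $W$. Apply the induction hypothesis to $W'\subset W\cap u^\perp$.

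(2) Up to an isometry of its ambient space, $\cU_u$ is determined by the signs of $u\cdot x$ for $x$ in the rules. So $\{u:r(\cU_u)\ge s\}$ is a finite union of cones defined by rational equalities and inequalities. The $s$-directions are the non-zero elements of its polar cone, which is a rational polyhedral cone.

(3) and (4) follow from (1), since $(\cU_u)_{u'}$ and $\cU_{u+\eps u'}$ have the same rules for $u'\perp u$ and small $\eps>0$.
\end{proof}

Fix an integer $K\ge R$, to be chosen in Lemma \ref{lem:toaxis}. A site $x$ is a \emph{helper} if $x+B_K$ is empty. Let $W$ be spanned by lattice vectors. In the \emph{$\cU$-process started from $I$ and confined to $\Lambda\subset W$}, the sites of $I$ are infected at the beginning. A lattice site $x\in\Lambda$ then becomes infected if
\begin{itemize}
\item $x+X$ is infected for some $X\in\cU$, or
\item $x$ is a helper and, in the case $W=\R^d$, has an infected nearest neighbor.
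\end{itemize}
A set is \emph{spanned} if the process started from $\emptyset$ and confined to it infects all its lattice sites.

\subsection{Droplets and cylinders}

Fix a finite set $Y=-Y$ of non-zero lattice vectors which spans $W$ and contains every rule. When $W=\R^d$ it should also contain the unit vectors. Constants may depend on $W,\cU,Y$ and $K$. Consider the zonotopes
\[
Z=z+\sum_{y\in Y}[0,\sigma_y]\,y,\qquad z\in W,\quad\sigma_y\ge1,
\]
with \emph{base point} $z$ and \emph{sides} $\sigma_y$. For an integer $n$, we say that $Z$ has \emph{size} $n$ if all its sides are in $[n,2n]$. It then contains the ball of $W$ of radius $\alpha n$ around $z$, and has diameter at most $Cn$.

We call $Z$ a \emph{droplet} if it has no lattice point on its boundary in $W$. Given $w\in Y$, a \emph{cylinder} is a set $\Gamma=Z+\R w$ with no lattice point on its boundary, and its \emph{axis} is $z+\R w$. The \emph{height} of $x$ is $h(x)=x\cdot w/|w|^2$. For any set $S$, we write $S[t,t')$ for its lattice points of height in $[t,t')$.

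The facet of $Z$ with outer normal $u$ is
\begin{equation}\label{eq:facet}
z+\sum_{y\cdot u>0}\sigma_yy+\sum_{y\cdot u=0}[0,\sigma_y]\,y,
\end{equation}
a zonotope with generators $Y\cap u^\perp$. The facets of $Z+\R w$ are obtained by adding $\R w$ to those with $u\cdot w=0$.

\begin{lem}\label{lem:facet}
Let $x$ be in the relative interior of a facet of $Z$, or of $Z+\R w$, with outer normal $u$. Then $x+y$ is an interior point of that set for every $y\in Y$ with $y\cdot u<0$.
\end{lem}

\begin{proof}
In \eqref{eq:facet} the coefficient of $y$ is $0$ and that of $-y$ is at least $1$. Hence $x+2y$ belongs to the set, and it is not in the hyperplane of the facet. Its midpoint with $x$ is therefore interior.
\end{proof}

Now increase finitely many sides continuously, one after another. For almost every base point, no lattice point ever lies on a face of codimension two, since such a face sweeps part of a hyperplane. Likewise, none lies on the boundary at the moments when we switch sides. We always assume this, as a small shift does not change the lattice points of a droplet or a cylinder.

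While $\sigma_y$ increases, lattice points enter through facets with $u\cdot y>0$. The normals can be taken integer, so this occurs at most $C$ times per unit increase. We say that these facets are \emph{met}. Each is a lattice translate of a droplet, or a cylinder, in $W\cap u^\perp$. Lemma \ref{lem:facet} gives the following.

\begin{observation}\label{obs:facet}
Suppose that when a facet is met, all interior lattice points are infected. Then each step of the $\cU_u$-process confined to the facet is a step of the $\cU$-process. This includes the infection of helpers when $W=\R^d$, since every site of the facet has a neighbor in the interior.
\end{observation}

To pass from all sides equal to $n$ to given sides of size $N\ge n$, we use \emph{doubling}. Raise the sides one at a time to $\min(2n,N)$, repeat until they all equal $N$, and then raise them to their final values. All the intermediate sets have a size $n'\in\{n,2n,4n,\dots\}\cup\{N\}$, and at most $Cn'$ facets are met at size $n'$.

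\subsection{Funnels}

A funnel is an infected set that starts from a small seed and widens gradually to a given cylinder, and whose infection never relies on sites far ahead.

\begin{defn}\label{def:funnel}
Let $\Gamma$ be a cylinder of size $N$ and $C_1$ a constant. A \emph{funnel ending at height $a$} consists of cylinders $\Gamma_0\subset\dots\subset\Gamma_m=\Gamma$ with a common base point and sizes $n_0\le\dots\le n_m=N$, heights $a_{-1}<a_0<\dots<a_{m+1}=a$, and a set $V\subset\Gamma[a_{-1},a+C_1N)$, satisfying (F1)--(F4) below. We put $\Gamma_j=\Gamma_0$ and $n_j=n_0$ for $j<0$, and $\Gamma_{m+1}=\Gamma$, $n_{m+1}=N$. We let $n(t)=n_j$ for $t\in[a_j,a_{j+1})$, and $n(t)=N$ for $t\ge a$. The index $j$ ranges over $-1,\dots,m$.
\begin{enumerate}
\item[(F1)] Corresponding sides of $\Gamma_j$ and $\Gamma_{j+1}$ differ by at most $1$, and $n_{j+1}\le2n_j$. The difference $a_{j+1}-a_j$ is an integer, at least $(2n_j)^{d+2}$.
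\item[(F2)] $\Gamma_j[a_j,a_{j+1})\subset V[a_j,a_{j+1})\subset\Gamma_{j+1}$.
\item[(F3)] The \emph{seed} $V[a_{-1},a_0)$ consists of helpers. Any other site of $V$, of height $t$, is infected by the process started from the seed and confined to $V\cap\{h<t+C_1n(t)\}$.
\item[(F4)] If $W=\R^d$, then for $t\in(a+\Z)\cap[a_j,a_{j+1})$ at least a fraction $q/2$ of $\Gamma_j[t,t+1)$ is empty.
\end{enumerate}
The \emph{length} of the funnel is $a-a_{-1}$.
\end{defn}

\begin{prop}\label{prop:growth}\leavevmode
\begin{enumerate}
\item[(A)] Let $w\in Y$ be an $s$-direction, where $s\ge1$, and $s\ge2$ if $W=\R^d$. There is $C_1$ such that, for $N\ge\lambda_{s-1}$, any cylinder of size $N$ and any $a$, a funnel ending at $a$ and of length at most $\lambda_sN^C$ exists with probability at least $1-e^{-N^\alpha}$. If $s\ge2$, we may also require $n_0\ge q^{-C_0}$ for any constant $C_0$ fixed in advance.
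\item[(B)] Let $W\ne\R^d$ and let $\cU$ be $s$-regular. A droplet of size $N\ge\lambda_s$ is spanned with probability at least $1-e^{-N^\alpha}$, and with probability $1$ if $s=0$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $\dim W$. Statement (B) is trivial if $\emptyset\in\cU$, which covers $s=0$ and $W=\{0\}$. Assume both statements in lower dimensions. Lemma \ref{lem:families} allows us to apply them to the facets below.

\emph{Advancing.} Let $\Gamma'=Z+\R w$ be a cylinder of size $n\ge\lambda_{s-1}$. For a large constant $b$ and any $t$, we can slide $Z$ along $w$ to heights in $[t-bn,t)$, and then increase $\sigma_w$ by at most $Cn$ so that it covers $\Gamma'[t,t+1)$ while staying below height $t+bn$. The facets met have $u\cdot w>0$. They have size $n$, and their induced families are $(s-1)$-regular.

Call $t$ \emph{passable} for $\Gamma'$ if all these facets are spanned and, when $W=\R^d$, at least a fraction $q/2$ of $\Gamma'[t,t+1)$ is empty. In that case $\Gamma'[t-bn,t)$ infects $\Gamma'[t,t+1)$ using only $\Gamma'[t-bn,t+bn)$. By (B) and the Chernoff bound, $t$ is passable with probability at least $1-e^{-n^\alpha}$. It is always passable if $s=1$.

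\emph{Widening.} Let $n_0$ be an integer of the form $\lambda_{s-1}$, to be fixed shortly. Grow the cylinder with all sides $n_0$ to $\Gamma$ by doubling. Record intermediate cylinders $\Gamma_0,\dots,\Gamma_m$ so that, from each to the next, a single side changes, by at most $1$, and lattice points enter at no more than one instant. This can be done with at most $Cn$ cylinders of each size $n$. The facets met have $u\cdot w=0$, so (A) applies to them, with a constant $C_1'$ and a length $\lambda_sn_j^C$. Let $L_j\ge(2n_j)^{d+2}$ be an integer of the same form, at least twice this length. Put $C_1=C_1'+b+C$.

\emph{A trial.} Given $a_0\in a+\Z$, let $a_{-1}=a_0-(2n_0)^{d+2}$, and $a_{j+1}=a_j+L_j$ for $0\le j<m$. The trial at $a_0$ \emph{succeeds} if:
\begin{enumerate}
\item[(i)] all sites of $\Gamma_0[a_{-1},a_0)$ are helpers;
\item[(ii)] for $0\le j<m$, all $t\in(a+\Z)\cap[a_j,a_{j+1}+C_1n_j)$ are passable for $\Gamma_j$;
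\item[(iii)] for $0\le j<m$, each facet met between $\Gamma_j$ and $\Gamma_{j+1}$ has a funnel ending at $a_{j+1}$ of length at most $L_j/2$.
\end{enumerate}
The probability that (ii) or (iii) fails is at most $\sum_{n\ge n_0}Cne^{-n^\alpha}$ if $s=1$, and at most $\sum_{n\ge n_0}\lambda_sn^Ce^{-n^\alpha}$ if $s\ge2$. In the second case $\log\lambda_s$ is of the form $\lambda_{s-1}$. So in both cases we can fix $n_0$ to make this probability at most $1/2$, and also $n_0\ge q^{-C_0}$ when $s\ge2$. Event (i) has probability at least $q^{n_0^C}\ge1/\lambda_s$. All three events are decreasing in $\eta$, so by the Harris inequality a trial succeeds with probability at least $1/\lambda_s$.

A trial involves a range of at most $\lambda_sN^C$ heights. For a suitable $L=\lambda_sN^C$, we can therefore place enough independent trials between heights $a-L$ and $a-(2N)^{d+2}$ for one to succeed with probability at least $1-e^{-N}$. We ask in addition that all $t\in(a+\Z)\cap[a-L,a)$ be passable for $\Gamma$. This is automatic if $s=1$. Otherwise it fails with probability at most $Le^{-N^\alpha}$, which is small enough once $N\ge\lambda_{s-1}$ with a large constant.

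\emph{The funnel.} Take a successful trial. We claim, by induction on $j$, that the seed infects $\Gamma_j[a_j-bn_j,a_j)$ using only heights below $a_j+C_1n_j$. For $j=0$ this set is part of the seed.

Given the claim for $j$, advancing infects each site of $\Gamma_j$ of height $t$ in the range of (ii), using only heights below $\max(a_j+C_1n_j,\,t+bn_j)$. For $j=m$ the same holds up to height $a$. A site of height $t$ in one of the funnels of (iii) needs only the sites of that funnel below $t+C_1'n_j$, and the sites of $\Gamma_j$ within distance $C$ of those. By Observation \ref{obs:facet}, it is infected using heights below $t+C_1n_j$. These funnels contain their whole facets between heights $a_{j+1}-(2n_j)^{d+2}$ and $a_{j+1}$, which gives the claim for $j+1$.

Let $V$ be the set of sites infected in this construction. We have just checked (F3), and the other properties hold by construction. This proves (A).

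\emph{Proof of (B).} We may assume $1\le r(\cU)\le s$. Take a lattice $s$-direction $w$, and let $n=\lceil N^\eps\rceil$ for a small constant $\eps$. Apply (A), with generators $Y\cup\{\pm w\}$, to the cylinder with all sides $n$ and the base point $z$ of our droplet, taking $a=h(z)+Cn$. The funnel contains the lattice points of $z+\sum_{y\in Y}[0,n]y$. It lies within distance $\lambda_sn^C\le\alpha N$ of $z$, hence in the droplet. Its seed gets infected because $W\ne\R^d$.

We now reach the whole droplet by doubling. At most $CN$ facets are met, all $s$-regular and of size at least $n$. For $N\ge\lambda_s$ with a large enough constant, the induction hypothesis applies to them. The total probability of failure is at most $CNe^{-n^\alpha}$.
\end{proof}

\section{Growth with conservation}\label{sec:cons}

In this section $r<\infty$, $s=\max(r,2)$, and $\cU$ is the family of rules of the model. We fix a lattice $s$-direction $w$ and take $Y=(B_R\setminus\{0\})\cup\{\pm w\}$.

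\begin{prop}\label{prop:exchange}
Let $q\le1/2$, $N\ge\lambda_{s-1}$, and let $e$ be a unit vector. There is a decreasing event $G$, determined by $B_\ell$ with $\ell=\lambda_sN^C$, such that $\mu_q(G)\ge1-e^{-N^\alpha}$ and the following holds. Every $\eta\in G$ is joined to $\eta^{0,e}$ by a path of legal exchanges in $B_\ell$, all of whose configurations differ from $\eta$ in at most $N^C$ sites.
\end{prop}

By raising the threshold for $N$, we may assume $\log\ell\le N$.

\subsection{Storing particles}

A \emph{route} in a configuration $\xi$ is a nearest-neighbor path of empty sites whose edges all have positive rate in $\xi$. One additional particle can follow a route in either direction. We write $\xi^U$ for $\xi$ with the set $U$ emptied.

Fix an integer $M>2R+2$. A \emph{cube} is a set $Q=Mx+\{0,\dots,M\}^d$ with $x\in\Z^d$, and its \emph{core} is $Mx+\{R+1,\dots,M-R-1\}^d$. Its \emph{boundary} consists of its sites having some coordinate divisible by $M$. The boundary is connected, because $d\ge2$.

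Let $U$ be finite and let $\cQ$ be a set of cubes with $Q+B_R\subset U$. A configuration is \emph{stored} for $(U,\cQ)$ if all its particles in $U$ lie in the cores of $\cQ$, and at least two of these cores are empty.

\begin{lem}\label{lem:store}
Suppose that any two cubes of $\cQ$ are joined by a route in $\xi^U$. Consider configurations that agree with $\xi$ outside $U$.
\begin{enumerate}
\item Any two stored configurations with the same number of particles in $U$ are connected.
\item Let $x\notin U$ be occupied, and joined to a cube of $\cQ$ by a route in $\xi^{U\cup\{x\}}$. Then any stored configuration with at least $3M^d$ vacancies in the cores is connected to one that is stored for $(U\cup\{x\},\cQ)$ and unchanged outside $U\cup\{x\}$.
\end{enumerate}
Outside $U$, these paths move only one particle at a time, along the given routes.
\end{lem}

\begin{proof}
Whenever a route enters the interior of a cube of $\cQ$, replace that excursion by a path on the boundary of the cube. The new path stays at distance more than $R$ from the cores of $\cQ$, so it is a route whatever these cores contain.

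Since $r<\infty$, there are a direction $u$ and a rule $X\subset\{y:y\cdot u<0\}$. Let $e'$ be an exit of $X$. In the core of $Q\in\cQ$, choose a particle whose position $y$ minimizes $y\cdot u$. As long as $y+ke'\in Q$, the set $y+ke'+X$ is empty: it lies in $U$, meets no other core, and has a smaller scalar product with $u$ than $y$. So this particle can move in a straight line to the boundary of $Q$. In this way a core can be emptied. By reversal, any pattern can be built in an empty core from particles delivered to the boundary.

Hence the particles of any chosen cores can be transferred to a set of empty cores, and arranged there in any pattern with the right number of particles. In particular we can interchange an empty core with any other core. Using two empty cores as temporary space, we can also rearrange the contents of any two other cores arbitrarily. These operations prove (1).

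For (2), use (1) to make three cores empty, and bring the particle from $x$ into one of them.
\end{proof}

\subsection{Windows}

We want to apply Lemma \ref{lem:store} to short portions of a funnel. A site near the side of a cylinder need not be joined to its middle by a route, even when the cylinder is empty. Helpers remedy this.

\begin{lem}\label{lem:toaxis}
The constant $K$ can be chosen, depending only on $R$, $Y$ and $w$, so that the following holds for any funnel in $\R^d$ with $n_0$ large. Every $x\in V[a_0-1,a)$ is joined to a site within distance $1$ of the axis by a nearest-neighbor path such that, for each site $y$ of the path,
\[
y+B_R\subset x+B_K\qquad\text{or}\qquad y+B_R\subset V[h(x)-K,h(x)).
\]
The second inclusion holds at the end of the path.
\end{lem}

\begin{proof}
Distances are taken in the supremum norm. Let $h(x)\in[a_j,a_{j+1})$, and let $z'$ be the point of the axis at height $h(x)$. By (F1) and (F2), $x$ is within distance $C$ of $\Gamma_{j-1}$, and $|x-z'|\le Cn_j$. Also, $\Gamma_{j-1}$ contains the ball of radius $\alpha n_j$ around $z'$. By convexity, for a large constant $C_2$ the point $x'=x+C_2(z'-x)/n_j$ has its $(R+2)$-neighborhood in $\Gamma_{j-1}$, and so does the whole segment $[x',z']$.

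Shift this segment by $-C_3w$, with $C_3$ a constant, so that the neighborhood lies below height $h(x)$. The path goes from $x$ to the start of the shifted segment, a bounded distance away, and then follows the segment within distance $1$. For large $K$ it has the stated property, since $V$ contains $\Gamma_{j-1}[h(x)-K,h(x))$.
\end{proof}

Let $\eta'$ and $\eta''$ be independent with law $\mu_{q/2}$. Take a cylinder with all sides $N$ and base point within distance $1$ of the origin. By Proposition \ref{prop:growth}, with probability at least $1-e^{-N^\alpha}$ it has a funnel for $\eta'$ ending at $a=2$. Fix one, as a function of $\eta'$. Note that $0,e\in V$.

Cut each interval $[a_j,a_{j+1})$ into integer intervals $[t,t')$ of lengths between $n_0$ and $2n_0$, and call the sets $V[t,t')$ \emph{slabs}. The \emph{cubes of the slab} are those whose $(K+2)$-neighborhood in $\R^d$ lies in the convex set $\Gamma_j\cap\{t\le h<t'\}$. The fraction of a slab lying outside the cores of its cubes is at most $C/M+CM/n_0$. By (F4), the fraction that is empty in $\eta'$ is at least $q/5$. Choose $M=\lceil C/q\rceil$ with $C$ large, and then $n_0\ge q^{-C_0}$ with $C_0$ large. Then
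\begin{equation}\label{eq:room}
\text{each slab has more core sites than it has particles in }\eta'.
\end{equation}

For integers $t\ge a_0$, let $V_t$ be the set infected by the process started from the seed and confined to $V\cap\{h<t\}$. By (F3),
\begin{equation}\label{eq:lag}
V\cap\{h<t-C_1n(t)\}\subset V_t\subset V\cap\{h<t\}.
\end{equation}
List $V$ in an order of infection for which every $V_t$ is an initial segment. Each $x$ outside the seed has an earlier neighbor, its \emph{parent}. If $x$ was infected by a rule, the parent is $x$ plus an exit of that rule. If $x$ was infected as a helper, the parent is an already infected neighbor.

Let $H=N^{d+2}$, $t_0=a_{-1}$, $V_{t_0}=\emptyset$, and $t_i=a_0+(i-1)H$ for $1\le i\le J$, where $J$ is maximal with $t_J\le a-H$. Divide $V$ into the \emph{pieces}
\[
P_i=V_{t_{i+1}}\setminus V_{t_i}\quad(0\le i<J),\qquad P_J=V\setminus V_{t_J}.
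\]
Thus $P_0$ is the seed, and $0,e\in P_J$. A \emph{window} $U$ is a piece $P_i$ together with an initial segment, possibly empty, of the next piece. Let $\tau\le a$ be maximal with $V[t_i,\tau)\subset U$, and let $\cQ(U)$ consist of the cubes of the slabs in $V[t_i,\tau)$.

\begin{lem}\label{lem:window}
Let $U$ be a window. When $U$ is empty, any two cubes of $\cQ(U)$ are joined by a route in $U$. The number of sites in their cores exceeds the number of particles of $\eta'$ in $U$ by at least $3M^d$.
\end{lem}

\begin{proof}
By convexity each cube is joined to the axis, at constant height, by a path whose $R$-neighborhood lies in its slab. The slabs are consecutive, so we may then follow the axis.

There is an integer $t\le a+CN$ with $V_t\setminus V_{t_i}\subset U\subset V_{t+1}\setminus V_{t_i}$, and with $t\ge t_i+H$ if $i\ge1$ and $t\ge a_0$ if $i=0$. Put $n=n(t)$. In both cases $t-t_i\ge n^{d+2}$, by (F1) in the second. By \eqref{eq:lag}, at least $n^{d+1}/3$ slabs contribute to $\cQ(U)$, and at most $Cn^d$ sites of $U$ lie outside them. By \eqref{eq:room} the excess is at least $n^{d+1}/3-Cn^d\ge3M^d$.
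\end{proof}

Let $1\le i<J$ and $x\in P_{i+1}$. The chain of successive parents of $x$ starts above height $t_i+H-C_1N$ and ends in the seed, and each step changes the height by at most $1$. So before going below $t_i+H/3$, it visits at least $H/4$ distinct sites of height in $[t_i+H/3,t_i+2H/3]$. Call the pair $(\eta',\eta'')$ \emph{good} if the funnel exists and, for all such $i$ and $x$, one of these sites is a helper for $\eta''$. The chains depend only on $\eta'$, so the pair fails to be good with probability at most
\begin{equation}\label{eq:good}
e^{-N^\alpha}+C\ell^d\exp(-\alpha q^CH).
\end{equation}
For $N\ge\lambda_{s-1}$ the second term is smaller than the first.

\subsection{Proof of Proposition \ref{prop:exchange}}

Let $G$ be the set of $\eta$ such that, for some good pair, $\eta\vee\bone_{\{0,e\}}\le\eta'\wedge\eta''$ on $B_\ell$. This event is decreasing. The vacancies of $\eta'\wedge\eta''$ have density at most $q$, and conditioning on $\eta(0)=\eta(e)=1$ costs a factor of at most $4$. Thus $\mu_q(G^c)$ is at most four times \eqref{eq:good}.

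Fix $\eta\in G$ and a corresponding good pair. For each piece choose a configuration on $P_i$ that is stored for $(P_i,\cQ(P_i))$ and has as many particles as $\eta$ has in $P_i$. It exists by Lemma \ref{lem:window}. Say that $P_i$ is \emph{on} when it carries this configuration, and \emph{off} when it agrees with $\eta$. The empty piece $P_0$ is always on.

\emph{Claim.} Let $\xi$ agree with $\eta$ outside $V$, with each piece either on or off. If $P_i$ is on and $P_{i+1}$ is off, then $\xi$ is connected to the configuration obtained by turning $P_{i+1}$ on.

Start with $U=P_i$ and add the sites of $P_{i+1}$ in order, keeping the configuration stored for $(U,\cQ(U))$. The set $\cQ(U)$ only grows, and $U$ always contains as many particles as it does in $\eta\le\eta'$. Nothing needs to be done when the next site $x$ is empty. When it is occupied, Lemmas \ref{lem:store} and \ref{lem:window} show that it suffices to find a route in $\zeta=\xi^{U\cup\{x\}}$ from $x$ to a cube of $\cQ(U)$.

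First observe that if $y\in U\cup\{x\}$ is a helper for $\eta'$ or $\eta''$, then $y+B_K$ is empty in $\zeta$. Indeed, a site that is empty in $\eta$ and occupied in $\zeta$ lies in a core of a piece other than $P_i$ and $P_{i+1}$. It is therefore at distance more than $K$ from $y$.

Now follow the chain of parents of $x$. If $i\ge1$, stop at the helper for $\eta''$ given by the definition of a good pair. If $i=0$, stop on entering the seed, which is also at a helper. The sites that the rules use along this chain precede $x$ and have height at least $t_i$, so they lie in $U$. By this and the previous paragraph, the chain is a route in $\zeta$. Lemma \ref{lem:toaxis} continues it to the axis, and along the axis it reaches a cube of $\cQ(U)$.

We end with a configuration stored for the window $P_i\cup P_{i+1}$. The configuration with both pieces on is also stored for this window, since its set of cubes contains $\cQ(P_i)$ and $\cQ(P_{i+1})$. Lemma \ref{lem:store}(1) proves the claim.

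By the claim and its reversal, $P_{i+1}$ can be switched on or off whenever $P_i$ is on. This is the constraint of the East model, and we use its well-known logarithmic strategy \cite{SE,CDG}, as is done for spin models in \cite{MMT}. To switch a piece at distance $k$ from a piece that is on, recursively switch on the piece halfway between them, then switch the target, then switch the halfway piece off. This turns $P_J$ on, and leaves $P_1,\dots,P_{J-1}$ off, with at most $\log_2J+3$ pieces on at any time. Each piece has at most $N^C$ sites and $\log J\le N$, so at most $N^C$ sites ever differ from $\eta$.

The same good pair serves for $\eta^{0,e}$, which has the same number of particles as $\eta$ in every piece. Its path ends at the same configuration, and we join the two paths. \qed

\section{Proof of Theorem \ref{thm:erg}}\label{sec:erg}

\subsection{Part 1}

Apply Proposition \ref{prop:exchange} at $\min(q,1/2)$, recall that $G$ is decreasing, and let $N\to\infty$. \qed

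\subsection{Part 2}

Since $\mu_q$ is invariant under exchanges, in an ergodic model almost every configuration is connected to all its finite permutations. In particular every site can be emptied. We show that this fails.

\begin{observation}\label{obs:vertex}
If $x$ belongs to a polytope $P$ of dimension at most $d$, there is a vertex $p$ of $P$ with $x+\frac1{d+1}(P-p)\subset P$. Indeed, $x$ is a convex combination of $d+1$ vertices, and one of them has weight at least $1/(d+1)$.
\end{observation}

Let $Z=\sum_{y\in B_R}[0,d+1]y$, let $x\in Z\cap\Z^d$, and let $p$ be as above. The vertex $p$ maximizes the scalar product with some $u$ that is orthogonal to no element of $B_R\setminus\{0\}$. If $y\in B_R$ and $y\cdot u<0$, then $p+(d+1)y\in Z$, and so $x+y\in Z$. Since $-u$ is stable, every rule contains such a $y$. Hence, on the event that $Z$ is filled, none of its particles can ever jump. \qed

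\subsection{Part 3}

A site that can be emptied belongs to the bootstrap percolation closure of the vacancies. This is the smallest set that contains them, and contains $x$ whenever it contains $x+X$ for a rule $X$. For a subcritical family, the origin lies in this closure with probability $O(q^{2/3})$ \cite[Theorem 2.1]{BBMSsub}; see also \cite{HS}. So the model is not ergodic for small $q$.

Now let $q$ be close to $1$. Call $x$ \emph{free} if $x+B_R$ is empty in $\eta\vee\bone_{\{0,e\}}$. We use a standard property of finitely dependent percolation of high density in $d\ge2$, which follows from \cite{LSS} and a Peierls argument on blocks of side $R$. Almost surely there is an infinite nearest-neighbor cluster $\cC$ of free sites whose complement has only finite components, even when sites at distance at most $R$ are considered adjacent. Let $F$ be the component of the complement containing $0$ and $e$.

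Take $u$ and a rule $X\subset\{y:y\cdot u<0\}$, and treat the particles of $F$ in increasing order of $u\cdot x$. All sites outside $F$ within distance $R$ of it are in $\cC$, hence empty. So, as in Lemma \ref{lem:store}, each particle can move in a straight line along an exit of $X$ until it reaches $\cC$. From there it can travel to any site of $\cC$, provided that the particles moved earlier are out of the way.

We do this for both $\eta$ and $\eta^{0,e}$, with the same destinations. Choose the destinations in reverse order, each at distance more than $2R$ from $F$ and from the paths of all later particles in both configurations. Then all the moves are legal, and the two final configurations coincide. \qed

\section{Proof of Theorem \ref{thm:D}}\label{sec:D}

\subsection{Preliminaries}

We say that a finite permutation $\pi$ of the sites has \emph{cost} $T$ on an event $G$ if, for every $\Phi$ as in Definition \ref{def:D},
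\[
\mu\big[\bone_G\,(\Phi(\pi\eta)-\Phi(\eta))^2\big]\le T\,\cE(\Phi).
\]
Costs are invariant under translations. Suppose that $\pi_1,\dots,\pi_n$ have cost $T$ on $G_1,\dots,G_n$. By the Cauchy--Schwarz inequality and the invariance of $\mu$, their product has cost $n^2T$ on the event that each $\pi_j$ is applied to a configuration in $G_j$.

\begin{lem}\label{lem:cost}
Suppose that each $\eta\in G$ is joined to $\pi\eta$ by a legal path in a finite set $\Lambda$, whose configurations differ from $\eta$ in at most $m$ sites. Then $\pi$ has cost $C(|\Lambda|+1)^{2m+1}$ on $G$.
\end{lem}

\begin{proof}
After erasing loops, each path has length at most $(|\Lambda|+1)^m$. A given configuration lies on the paths of at most $(|\Lambda|+1)^m$ starting points, all with the same number of particles in $\Lambda$. Positive rates are bounded below. Apply the Cauchy--Schwarz inequality along the paths, and sum over the edges of $\Lambda$.
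\end{proof}

The next lemma is a version of the comparison with a percolation cluster used for the Kob--Andersen model in \cite{SKA}.

\begin{lem}\label{lem:perc}
There is $\eps_0>0$ with the following property. Suppose that, for each $i$, the exchange of $0$ and $3\ell e_i$ has cost $T$ on an event $E_i$ of probability at least $1-\eps_0$. Suppose that $E_i$ depends only on the sites within distance $\ell$ of the segment $[0,3\ell e_i]$, its endpoints excluded. Then $D\ge\alpha/T$.
\end{lem}

\begin{proof}
Call an edge of the lattice $3\ell\Z^d$ open if the corresponding translate of $E_i$ occurs. This percolation is finitely dependent, with a range independent of $\ell$. It is measurable for the $\sigma$-field $\mathcal F$ of the sites outside $3\ell\Z^d$.

Fix $\Phi$. For $x\in3\ell\Z^d$, let $\psi(x)$ be the conditional expectation given $\mathcal F$ of the increment of $\Phi$ when $\eta(x)$ goes from $0$ to $1$. Then $\psi(x)-v\cdot x$ is stationary and bounded. For neighbors $x,y$ of this lattice, write $\Phi_{jk}$ for $\Phi$ with $(\eta(x),\eta(y))$ set to $(j,k)$. Averaging first over $\eta(x)$ and $\eta(y)$ shows that $\psi(y)-\psi(x)=\mu[\Phi_{01}-\Phi_{10}\mid\mathcal F]$. By Jensen's inequality,
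\begin{equation}\label{eq:jensen}
2q(1-q)\,\mu\big[\bone_{\{xy\text{ open}\}}(\psi(y)-\psi(x))^2\big]\le T\cE(\Phi).
\end{equation}

Let $|v_i|$ be maximal. Consider a planar $2n\times n$ rectangle of $3\ell\Z^d$ whose long side is parallel to $e_i$. For small $\eps_0$, the expected number of edge-disjoint open crossings in the long direction is at least $\alpha n$, by \cite{LSS}, Menger's theorem and a Peierls argument. Along each crossing $\psi$ changes by at least $3\ell n|v_i|-O(1)$. So the sum of $|\psi(y)-\psi(x)|$ over the open edges of the rectangle has expectation at least $\alpha|v|n^2$ for large $n$. By stationarity, the expectation in \eqref{eq:jensen} is at least $\alpha|v|^2$ for some edge.
\end{proof}

\begin{cor}\label{cor:perc}
Let $q'=\min(q,1/2)$. Suppose that, for each $i$, the exchange of $0$ and $e_i$ has cost $T$ on a decreasing event $G_i$, determined by $B_\ell$, with $\mu_{q'}(G_i^c)\le\eps_0/(24\ell)$. Then $D\ge\alpha/(\ell^2T)$.
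\end{cor}

\begin{proof}
Write the exchange of $0$ and $3\ell e_i$ as a product of fewer than $6\ell$ exchanges of neighbors on the segment. Let $E_i$ be the event that, after both endpoints are filled, each factor is applied to a configuration in the corresponding translate of $G_i$. By monotonicity the same then holds whatever the endpoints contain, so the cost on $E_i$ is $36\ell^2T$. Finally $\mu_q(E_i^c)\le\mu_{q'}(E_i^c)\le4\cdot6\ell\,\mu_{q'}(G_i^c)\le\eps_0$.
\end{proof}

\subsection{Lower bound}

Let $r<\infty$. Apply Proposition \ref{prop:exchange} at $q'=\min(q,1/2)$, with $N=\lambda_{s-1}$ so large that $24\ell e^{-N^\alpha}\le\eps_0$. By Lemma \ref{lem:cost} the cost is at most $\exp(N^C)$. Corollary \ref{cor:perc} gives $D(q)\ge1/\exp_{s-1}((q')^{-C})$. This proves positivity in (1), and the lower bound in (1b).

For an arbitrary model and $q$ close to $1$, apply Lemma \ref{lem:perc} with $\ell=R$. Take for $E_i$ the event that all the sites on which it may depend are empty. A single particle can then walk along the segment, so $D(q)>0$.

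\subsection{The polynomial class}

Assume that the stable directions do not span $\R^d$. They form a finite union of rational cones, so some lattice vector $w\ne0$ is orthogonal to all of them. We construct a finite group of vacancies that moves back and forth along $w$.

Let $Y=(B_R\setminus\{0\})\cup\{\pm w\}$. Consider a cylinder $\Gamma'=Z+\R w$ with generic base point, and set $\theta(x)=\min\{t:x\in Z+tw\}$. The difference $\theta-h$ is bounded. Each site $x\in\Gamma'$ lies inside a facet of $Z+\theta(x)w$, whose normal satisfies $u\cdot w>0$ and is therefore unstable. By Lemma \ref{lem:facet},
\begin{equation}\label{eq:theta}
\text{there is a rule $X$ with }x+X\subset\Gamma'\cap\{\theta<\theta(x)\}.
\end{equation}
Following exits, we obtain a route from $x$ to height $-\infty$ in the configuration whose only vacancies are the sites of $\Gamma'$. Replacing $w$ by $-w$ gives a route to height $+\infty$.

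Fix a cylinder $\Gamma$ with all sides $2d+2$ and base point close to the origin. Call \emph{lanes} the classes of its sites that are joined by routes in $\bone_{\Gamma^c}$. The sites $0,e_1,\dots,e_d$ are in one lane. Every lane is unbounded in both directions, so there are finitely many. They are therefore all invariant under translation by $bw$, for some integer $b\ge4$. Let $\Sigma_i=\Gamma[ib-b/2,ib+b/2)$.

\begin{lem}\label{lem:lanes}
There are $H$ and a finite set $\Lambda$ with the following property. If $\Sigma_1,\dots,\Sigma_H$ are empty, then any permutation of $\Sigma_0\cup\Sigma_{H+1}$ that preserves the lanes can be performed by a legal path in $\Lambda$.
\end{lem}

\begin{proof}
By periodicity, an isolated particle can move between any two sites of its lane while overshooting their heights by at most a constant. We show next that particles in different lanes can pass each other.

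Let a bar denote projection along $w$. We can pick sites $x$ and $y$ in the two lanes with $\bar x\ne\bar y$, since a lane contained in a line is the whole lattice line. Let $p$ be the vertex of $\bar\Gamma$ that Observation \ref{obs:vertex} associates with $\bar x$, and put $S=(\bar\Gamma-p)/(2d+2)$. Then $\bar x+2S\subset\bar\Gamma$. If $\bar y\in\bar x+S$, then $\bar y+S\subset\bar\Gamma$, and $\bar x\notin\bar y+S$ because $0$ is a vertex of $S$. So one of $\bar x+S$ and $\bar y+S$ lies in $\bar\Gamma$ and contains exactly one of $\bar x,\bar y$.

Its preimage has sides $1$, and after a slight enlargement it is a cylinder $\Gamma'$ with the same lattice points. Say that $\Gamma'$ contains $x$. Then one particle can wait at a translate of $y$, outside $\Gamma'$, while the other passes it along the routes of $\Gamma'$. All this takes place in a bounded range of heights.

Now start from either of the two configurations to be joined. Consider the particles of $\Gamma$ that lie above $\Sigma_H$ and have $\theta\le\max_{\Sigma_{H+1}}\theta$. By \eqref{eq:theta}, we can draw them into the empty region in increasing order of $\theta$. Do the same at the other end, with $-w$ in place of $w$. The number of these particles is bounded independently of $H$. So for large $H$ we can leave them at widely separated heights, far from both ends.

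The two resulting configurations differ only in the positions of these particles, and have equally many of them in each lane. The moves described above connect them.
\end{proof}

Suppose that $\Sigma_i,\dots,\Sigma_{i+H}$ are empty for some $1\le i\le n$. If $i\ge2$, interchanging $\Sigma_{i-1}$ and $\Sigma_{i+H}$ by translation lowers $i$ by one. Repeat this until $i=1$, exchange $0$ and $e_j$, and undo the interchanges. By Lemmas \ref{lem:lanes} and \ref{lem:cost}, each step has bounded cost. Summing over $i$, the exchange of $0$ and $e_j$ has cost $Cn^3$ on the event that such an $i$ exists.

This event is decreasing, is determined by $B_{Cn}$, and fails with probability at most $\exp(-\alpha nq^C)$. Corollary \ref{cor:perc}, with $n$ a large power of $1/q$, proves (1a).

\subsection{The test function}

We turn to upper bounds. As in \cite{SKA}, they come from a function that legal exchanges rarely change.

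For a finite set $A$, let $\range A$ be the set of sites that are empty in some configuration connected to $\bone_{A^c}$. It is unchanged when $A$ undergoes a legal exchange. It is increasing in $A$, since a legal sequence of exchanges stays legal when vacancies are added. The \emph{clusters} of $A$ are the components of $\range A$, where $x$ and $y$ are adjacent if $x-y\in B_R$.

Vacancies in different clusters do not interact, so each cluster $S$ equals $\range{A\cap S}$. It is therefore also a cluster of any $A'$ with $A\cap S\subset A'\subset A$. From now on $A$ denotes the set of vacancies of $\eta$. Let $\chi(\ell)$ be the probability that $A\cap B_{3\ell}$ has a cluster of diameter larger than $\ell$.

\begin{lem}\label{lem:test}
For $\ell\ge R$ and $q\le1/2$, we have $D\le Cq^{-1}\ell^{2d+2}\chi(\ell)$.
\end{lem}

\begin{proof}
For $x\in A$, consider the cluster of $A\cap(x+B_\ell)$ containing $x$. Let $o(x)$ be its lexicographically first site if its diameter is at most $\ell$, and $o(x)=x$ otherwise. Take $f=-\bone_{\{0\in A\}}\,v\cdot o(0)$. Up to a formal constant, $\Phi=-\sum_{x\in A}v\cdot o(x)$.

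A legal exchange at $(0,e_i)$ affects only the terms with $x\in B_{\ell+1}$, so it changes $\Phi$ by at most $C\ell^{d+1}|v|$. Suppose that all clusters of $A\cap B_{3\ell}$ have diameter at most $\ell$. These clusters determine $o(x)$ for $x\in B_{\ell+1}$. The exchange preserves them, and preserves the number of vacancies in each. So in this case $\Phi$ does not change.
\end{proof}

The next lemma is where conservation slows down the models with $r=1$. Its invariant is a higher-dimensional form of the one used for the East-or model in \cite{S1d}.

\begin{lem}\label{lem:linear}
If the stable directions span $\R^d$, every cluster of a set of $n$ sites has diameter at most $Cn$.
\end{lem}

\begin{proof}
Fix a stable $u$ with $|u|=1$, and let $\kappa=1+R\sqrt d$. For a finite set, let $g_1\ge g_2\ge\cdots$ be the values of $u\cdot x$ on it. Call the set \emph{tight} if $g_k\ge g_1-\kappa(k-1)$ for all $k$.

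Consider a legal move of a vacancy between $x$ and $y$, where $u\cdot y<u\cdot x$. Since $u$ is stable, there is another vacancy $x'\in x+B_R$ with $u\cdot x'\ge u\cdot x$. So $g_1$ is preserved.

Tightness is preserved too. Otherwise, for some $k$ and $T=g_1-\kappa(k-1)$, we would have $u\cdot y<T\le u\cdot x$, with exactly $k$ vacancies of value at least $T$ before the move. But by tightness at least $k-1$ vacancies have value at least $T+\kappa$, and both $x$ and $x'$ have values in $[T,T+\kappa)$. This is a contradiction. It follows that for a tight set $S$, the values on $\range S$ lie in $[g_1-\kappa(|S|-1),g_1]$.

Let $S,S'$ be disjoint tight sets with top values $g_1\ge g_1'$, and suppose that $\range S+B_R$ meets $\range{S'}$. Then $g_1'\ge g_1-\kappa|S|$, and so $S\cup S'$ is tight. Start from singletons and merge such pairs for as long as possible. The final parts do not interact, so each cluster lies in $\range S$ for a single part $S$. This part is tight for every stable $u$, and we conclude by taking $d$ independent stable directions.
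\end{proof}

In this case $\chi(\ell)\le\mu(|A\cap B_{3\ell}|\ge\alpha\ell)\le(C\ell^dq)^{\alpha\ell}$. Lemma \ref{lem:test} with $\ell=\lceil q^{-1/(2d)}\rceil$ gives the upper bound in (1b) when $s=2$.

\subsection{Upper bound for higher resistance}

It remains to bound $\chi$ when $r\ge3$, including $r=\infty$. This is a question about bootstrap percolation. The construction below combines the merging procedure of \cite{AL} with versions of the icebergs of \cite{BBMSlower} and the perturbed faces of \cite{BBPS,BBMSsub}.

All families now have rules in $B_R$ and are considered in $\R^d$. By Lemma \ref{lem:families}(1), this does not decrease the resistance of an induced family. A function $g:\R^d\to\R$ is a \emph{barrier} for $\cU$ if, for every $x$ and every $X\in\cU$, some $y\in X$ satisfies $g(x+y)\ge g(x)$. For the rules of the model, vacancies that start in $\{g<0\}$ can then never leave this set.

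A maximum of barriers is a barrier, and so is $\min(0,g)$. Moreover, for $\eps$ small depending on $u$,
\begin{equation}\label{eq:tilt}
\begin{gathered}
\text{if $g$ is a $1$-Lipschitz barrier for $\cU_u$,}\\
\text{then $u\cdot x+\eps g(x)$ is a barrier for $\cU$.}
\end{gathered}
\end{equation}
Indeed, if a rule $X$ contains some $y$ with $y\cdot u>0$, we use this $y$. If not, $X\cap u^\perp\in\cU_u$.

Fix scales $2dR=\ell_0\le\ell_1\le\cdots$. A \emph{defect} is a triple $(z,m,t)$ with location $z\in\R^d$, weight $m>0$ and value $t\in\R$. A function $g$ \emph{avoids} it if $|g(z)-t|\ge m$. Consider a finite collection of defects, each with a \emph{level} $j\ge1$. It is \emph{$\delta$-sparse} if, for every $j$, the defects of level $j$ have weight at least $\ell_{j-1}$, and those located in any ball of radius $\ell_j$ have total weight at most $2^{-j}\delta\ell_j$. We use the same term for collections of balls, with centers as locations and radii as weights.

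Let $\cT$ be a finite set of vectors of length $1/2$ such that $\gamma(x)=\max_{u\in\cT}u\cdot x\ge\alpha|x|$. A \emph{cone} is a function $\gamma(\cdot-z)-\rho$ with $\rho\ge0$.

\begin{lem}\label{lem:cones}
Consider finitely many defects of weight at least $\ell_{j-1}$, with total weight at most $\vartheta\ell_j$ in any ball of radius $\ell_j$, where $\vartheta$ is small enough in terms of $\cT$. There are cones $\gamma_i$ with the following properties.
\begin{enumerate}
\item The function $g^*=\min(0,\min_i\gamma_i)$ satisfies $|g^*(z)-t|\ge2m$ for each defect.
\item The \emph{bases} $\{\gamma_i\le2\ell_{j-1}\}$ are disjoint, and $\gamma_i\ge2\ell_{j-1}-\ell_j$.
\item The bases lie in balls of radius at least $\ell_{j-1}$. Those of these balls that are centered in any given ball of radius $\ell_j$ have total radius at most $C\vartheta\ell_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with no cones and repeat the following two operations for as long as possible.

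If a defect violates (1), lower by $4m$ a cone that attains $g^*(z)$, after creating the cone $\gamma(\cdot-z)$ if $g^*(z)=0$. Assign the defect to this cone.

If the bases of two cones, with parameters $(z_1,\rho_1)$ and $(z_2,\rho_2)$, share a point $x$, replace them by the cone with parameters $(z_1+z_2-x,\ \rho_1+\rho_2+2\ell_{j-1})$. It inherits their defects, and it lies below both because $\gamma$ is subadditive.

Since $g^*$ only decreases, each defect is assigned at most once, and the procedure stops. Throughout, a cone whose defects have total weight $m^*$ satisfies $\rho+2\ell_{j-1}\le6m^*$. So its base, which contains its defects, lies in a ball of radius $Cm^*$. If all cones have $m^*\le\vartheta\ell_j$ before an operation, then $m^*\le2\vartheta\ell_j$ after it. The ball then has radius at most $\ell_j$, and the hypothesis gives $m^*\le\vartheta\ell_j$ again. Properties (2) and (3) follow.
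\end{proof}

\begin{prop}\label{prop:barrier}
Let $r(\cU)\ge k+1$, and consider a $\delta$-sparse collection of defects of levels at most $k$, with $\delta\le\delta_0$. There is a $1$-Lipschitz barrier $g$, with values in $[-\ell_k,0]$, that avoids them all. There is also a $C\delta$-sparse collection of balls of levels at most $k$, such that any sequence of points of $\{g<0\}$ with steps of length at most $\ell_0$ stays in one ball. The constants $\delta_0>0$ and $C$ depend only on $\cU$ and $k$, and only on $\cU$ if $r(\cU)=\infty$.
\end{prop}

\begin{proof}
We use induction on $k$, for all families at once. For $k=0$ take $g=0$.

Let $k\ge1$. By the definition of resistance and compactness, we can choose $\cT$ with $r(\cU_u)\ge k$ for every $u\in\cT$. Apply Lemma \ref{lem:cones} to the defects of level $k$, obtaining cones $\gamma_i=\gamma(\cdot-z_i)-\rho_i$. Apply the induction hypothesis for $\cU$ to the other defects, obtaining a barrier $g^0$ and its balls.

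For each $i$ and $u\in\cT$, we look for a function
\[
G_{i,u}(x)=u\cdot(x-z_i)-\rho_i+\eps g_{i,u}(x),
\]
with $\eps\le1/2$ as in \eqref{eq:tilt}. It should avoid the defects of levels below $k$, and also the defect $(z,3m,0)$ for each ball of $g^0$ with center $z$ and radius $m$. This amounts to asking that $g_{i,u}$ avoid a collection with shifted values and weights divided by $\eps$. That collection is $C'\delta$-sparse for a constant $C'$. So the induction hypothesis for $\cU_u$ provides $g_{i,u}$.

The function $G_i=\max_uG_{i,u}$ is then a $1$-Lipschitz barrier for $\cU$. It avoids the same defects, and $\gamma_i-\ell_{k-1}\le G_i\le\gamma_i$. In particular the sets $\{G_i<0\}$ are disjoint. Define
\[
g=G_i\ \text{ on }\{G_i<0\},\qquad g=g^0\ \text{ elsewhere}.
\]

Consider a ball $O$ of diameter $\ell_0$. If no $G_i$ vanishes in $O$, then $g$ agrees on $O$ with $g^0$ or with a single $G_i$. If $G_i$ vanishes somewhere in $O$, then $O$ lies in the base of $\gamma_i$. It also misses the balls of $g^0$, thanks to the added defects. So $g=\min(0,G_i)$ on $O$. This local description shows that $g$ is a $1$-Lipschitz barrier. It also shows that a sequence as in the statement stays in a single set $\{G_i<0\}$, or in $\{g^0<0\}$. We may therefore use the balls of $g^0$ together with those of Lemma \ref{lem:cones}.

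The defects of levels below $k$ are avoided by $g^0$ and by every $G_i$, hence by $g$. Those of level $k$ are avoided because $|g-g^*|\le\ell_{k-1}$. The bound $g\ge-\ell_k$ follows from Lemma \ref{lem:cones}(2).

Finally let $r(\cU)=\infty$. We use one set $\cT$ for all $k$, made of stable directions orthogonal to no element of $B_R\setminus\{0\}$. Then $C$ and $C'$ do not depend on $k$. The families $\cU_u$ have no rules, so every function is a barrier for them, and we construct $g_{i,u}$ directly as $\sum_{j<k}2^{-j}g_j^*$.

The terms are chosen for $j=k-1,\dots,1$ in turn. Apply Lemma \ref{lem:cones} to the defects of level $j$, with weights multiplied by $2^j$ and suitably shifted values, so that the partial sum misses each prescribed value by twice the weight. The later terms change the sum by at most $\ell_{j-1}$, so these defects remain avoided. This only requires $C'\delta$ to be small, independently of $k$.
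\end{proof}

We can now conclude. Fix a small $\delta'>0$, set $p_0=q$, and define
\[
\beta_j=\lceil p_{j-1}^{-1/(2d)}\rceil,\qquad p_j=\exp(-\delta'2^{-j}\beta_j),\qquad\ell_j=\ell_0\beta_1\cdots\beta_j.
\]
For small $q$, induction gives $\beta_j\ge4^j$ and $\beta_{j+1}\ge\exp(\alpha\sqrt{\beta_j})\ge\beta_j^2$. Hence $\ell_k\le\ell_0\beta_k^2$.

Partition $\Z^d$ into nested \emph{$j$-blocks} of side $\beta_1\cdots\beta_j$. A $0$-block is a site, and it is \emph{bad} if it is empty. A $j$-block is bad if it contains more than $\delta'2^{-j}\beta_j$ bad $(j-1)$-blocks. By induction this has probability at most $(\beta_j^dp_{j-1})^{\delta'2^{-j}\beta_j}\le p_j$.

Let $1\le k\le r-1$, and suppose that no $k$-block meeting $B_{3\ell_k}$ is bad. Inside these blocks, and for $j\le k$, consider each bad $(j-1)$-block that lies in a $j$-block which is not bad. Place at its center a defect of level $j$, weight $\ell_{j-1}$ and value $0$. This collection is $C\delta'$-sparse, so for small $\delta'$ Proposition \ref{prop:barrier} provides a barrier $g$.

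Every vacancy of $B_{3\ell_k}$ belongs to one of the blocks carrying a defect, and $g$ is negative on these blocks. So $\range{A\cap B_{3\ell_k}}\subset\{g<0\}$, and every cluster has diameter at most $C\delta'\ell_k\le\ell_k$. Thus $\chi(\ell_k)\le Cp_k$, and Lemma \ref{lem:test} gives
\[
D\le Cq^{-1}\beta_k^{4d+4}\exp\big(-\delta'\sqrt{\beta_k}\big).
\]
If $r<\infty$, take $k=r-1$. Since $\beta_k\ge\exp_{k-1}(q^{-\alpha})$, this is the upper bound in (1b). If $r=\infty$, the constants do not depend on $k$, and letting $k\to\infty$ gives $D=0$. This completes the proof of Theorem \ref{thm:D}. \qed

\section{Remark on examples and on the role of the dimension}\label{sec:remark}

All $d+2$ classes occur. The Kob--Andersen model that requires $k$ empty neighbors before and after a jump, $2\le k\le d$, has the stable directions of $k$-neighbor bootstrap percolation, and so $r=k$. Four more examples are obtained by allowing the exchange of $x$ and $x+e_i$ under the following conditions.
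\begin{enumerate}
\item The site $x-e_i$ or the site $x+2e_i$ is empty \cite{BT}. No direction is stable, and the model is in the polynomial class.
\item Both of these sites are empty. All directions are stable.
\item The site $x+2e_i$ and all the sites $x+e_j$, $j\ne i$, are empty. The unstable directions form the open negative orthant, and there is a phase transition.
\item The site $x+2e_i$ is empty. The stable directions form the closed positive orthant, so $r=1$ and they span $\R^d$.
\end{enumerate}

The fourth example is the conservative East model. On $\Z$ its critical parameter is $1/2$ \cite{S1d}. For $d\ge2$ it is ergodic at all densities, and $\log(1/D)$ lies between two positive powers of $1/q$. Lemma \ref{lem:linear} holds in both settings: $n$ vacancies reach a distance of order at most $n$. On the line they find about $qn$ further vacancies within that distance, which is too few to go on when $q$ is small. In higher dimension they find about $qn^d$. The second example shows another difference. For $d\ge2$ a model can have a positive diffusion coefficient without being ergodic, since particles go around the frozen regions.

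In the class with a phase transition, our results cover only $q$ close to $0$ and $q$ close to $1$. We do not locate the transition, and we do not know whether $D$ is positive throughout the interior of the ergodic phase.

\end{document}
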